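\documentclass[11pt]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sk}{\operatorname{skew}}
\renewenvironment{proof}{\medskip\noindent\textbf{Proof:}}{\hfill$\square$\par\medskip}
\newenvironment{proofof}[1]{\medskip\noindent\textbf{Proof of #1:}}{\hfill$\square$\par\medskip}

\title{Conforming Delaunay and Nonobtuse Triangulations\\ of Nearly Quadratic Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study how many points must be added to an $n$-vertex planar straight-line graph before its edges are covered by a Delaunay triangulation, or by a triangulation with no obtuse angle. We show that $\Oh(n^2\log n)$ points suffice for both problems. This improves Bishop's bound of $\Oh(n^{5/2})$ and matches the known $\Omega(n^2)$ lower bound up to the logarithmic factor.
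\end{abstract}

\section{Introduction}

Meshes for the finite element method must often follow a given system of boundaries. These boundaries form a \emph{planar straight-line graph} (PSLG): a finite set of points in the plane, together with non-crossing segments joining some of them. A triangulation \emph{conforms} to a PSLG if it uses all of the given points as vertices and each given segment is a union of its edges. Two kinds of conforming triangulation are of particular interest: Delaunay triangulations, and \emph{nonobtuse} triangulations, in which no angle exceeds $90^\circ$.

Both can be obtained from chains of tangent circles. A segment joining two points of a set is \emph{Gabriel} if the open disk having it as a diameter contains no point of the set. One tries to cut the given segments into Gabriel pieces. The difficulty is that a point added to one segment may fall into a disk of another, which must then be cut as well, and this process can circle through the graph many times. The worst-case number of points needed has been known only to lie between $\Omega(n^2)$ and $\Oh(n^{5/2})$. We show that the correct exponent is~$2$.

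\subsection{Related Work}

Edelsbrunner and Tan~\cite{ET} prove that every $n$-vertex PSLG has a conforming Delaunay triangulation of size $\Oh(n^3)$, and they describe examples that need size $\Omega(n^2)$. The lower bound also applies to nonobtuse triangulations, since a nonobtuse triangulation of a convex region is Delaunay. Bern, Mitchell, and Ruppert~\cite{BMR} use circle packings to find nonobtuse triangulations of linear size for polygons. For general PSLGs, Mitchell~\cite{Mit} achieves size $\Oh(n^2\log n)$ with angles up to $157.5^\circ$, and Tan~\cite{Tan} achieves size $\Oh(n^2)$ with angles up to $132^\circ$.

The closest work to ours is by Bishop~\cite{Bis}. He obtains size $\Oh(n^2/\varepsilon^2)$ with angles up to $90^\circ+\varepsilon$, and size $\Oh(n^{5/2})$ for nonobtuse and Delaunay triangulations. To our knowledge, the latter is the best previous bound for either problem. Bishop propagates points along circular arcs, finds $\Oh(n)$ disjoint ``return regions'' that all long propagation paths must enter, and bends the paths inside these regions until they merge or close up. Each region uses $\Oh(\sqrt n)$ auxiliary paths of $\Oh(n)$ points each. Sections~\ref{sec:tubes} and~\ref{sec:walls} are a variant of this framework, proved in the form that we need.

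Our way of counting the auxiliary paths has a parallel in the work of Alam \textit{et al.}~\cite{AEGKP} on balanced circle packings. They insert balanced binary trees into the long faces of a planar graph, and they balance nested trees by weight so that the losses at successive levels telescope to a single logarithm. We use a similar balancing by weight, together with three standard tools: heavy paths~\cite{ST}, randomly shifted quadtrees~\cite{Aro}, and random sampling~\cite{CS,SA}.

\subsection{New Results}

We prove the following statements for every PSLG with $n$ vertices:
\begin{itemize}
\item Its edges can be cut into Gabriel pieces by adding $\Oh(n^2\log n)$ points.
\item It has a conforming Delaunay triangulation of size $\Oh(n^2\log n)$.
\item It has a conforming nonobtuse triangulation of size $\Oh(n^2\log n)$.
\end{itemize}
These bounds are optimal up to the factor $\log n$, which we have not been able to remove.

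The new ingredient is Theorem~\ref{th:cost}: all return regions together need only $\Oh(n\log n)$ auxiliary paths. A weight-balanced hierarchy of length scales pays for every region that is not almost circular. In an almost circular region, we insert balanced binary trees into the cycle of edges that a path crosses. The amount by which the path fails to close then telescopes into terms that each depend on just three lines, and these terms can be summed over all regions at once.

\section{Sectors and Tubes}
\label{sec:tubes}

Extend the PSLG to a triangulation $\mathcal T$ of a convex polygon, of linear size. A \emph{gate} is an edge of $\mathcal T$ together with one of its two unit normals~$\nu$. From now on, $n$ denotes the number of gates. This changes $n$ only by a constant factor, and $n$ now also bounds the numbers of vertices and of triangle corners. We may assume that $n$ exceeds a suitable constant.

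The incircle of a triangle touches it at three \emph{contact points}. The three disks that are centered at the corners and have the neighboring contact points on their boundaries are mutually tangent. Their intersections with the triangle are its \emph{sectors}, and the center of a sector is its \emph{apex}. The \emph{radius} of a point of a sector is its distance from the apex.

\subsection{A Local Test for Gabriel Edges}

We will \emph{mark} finitely many points on the edges of $\mathcal T$, beginning with all vertices and all contact points. The marked points cut the edges into \emph{subedges}. Let $D(s)$ be the open disk with diameter~$s$. A marked point on the boundary of a triangle is \emph{safe} in that triangle if it lies in $D(s)$ for no subedge $s$ of the triangle. Marking more points only shrinks these disks, so a safe point stays safe.

\begin{lemma}
\label{lem:safe}
Let $x$ be a marked point at radius $d$ on one side of a sector of angle $\theta$, and let $x'$ be the point at radius $d$ on the other side. Suppose that the other side has a marked point within distance $\xi$ of~$x'$. Then $x$ is safe in the triangle of the sector if either
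\begin{enumerate}[(a)]
\item $\xi\le\theta^2d/5$, or
\item $x'$ lies between two marked points at distance at most $\delta$ from each other, and $\xi\delta\le(\theta d)^2/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The disk of a subedge of another sector lies inside the open disk defining that sector, so it misses~$x$. So does the disk of any subedge collinear with~$x$. It remains to consider a subedge on the other side of the sector, with endpoints at radii $a<a'$. Its disk contains $x$ exactly when $d^2-d(a+a')\cos\theta+aa'<0$, that is, when
$$(d-a)(a'-d)>d(a+a')(1-\cos\theta).$$
This forces $a<d<a'$, and then the left side is at most $\xi(a'-a)$. The right side is at least $d(a+a')\theta^2/5$. Either hypothesis now gives a contradiction.
\end{proof}

In particular, taking $\xi=0$, the corners and contact points of a triangle are always safe in it.

\begin{lemma}
\label{lem:global}
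If every marked point is safe in every triangle containing it, then every subedge is Gabriel for the set of marked points.
\end{lemma}

\begin{proof}
Suppose that a marked point $z$ lies in $D(s)$, and walk straight to $z$ from an interior point of~$s$. The walk enters a triangle $T$ having $s$ as a subedge. By hypothesis $z\notin T$, and the walk leaves $T$ through the interior of a subedge $s'$ whose endpoints are outside $D(s)$. The center of $D(s)$ lies in $T$, so the part of $D(s)$ beyond the line of $s'$ is contained in $D(s')$. Hence $z\in D(s')$. This argument can be repeated forever along the same walk, which is impossible.
\end{proof}

\subsection{Tubes}

A \emph{state} is a gate together with a point on its edge. A state is a \emph{loose end} if its point is marked but is not safe in the triangle that $\nu$ points into. By Lemma~\ref{lem:global}, our goal is to eliminate all loose ends.

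Parametrize each gate by length, in the direction $u$ for which $(u,\nu)$ is a positively oriented orthonormal frame. If the gate points into a triangle, the contact point splits it into two \emph{halves}, not necessarily equal, which we take to be closed on the left and open on the right. From a state in a half, follow the circular arc of constant radius across the corresponding sector. This \emph{step} arrives perpendicularly at another edge, and so defines a new state. We obtain an injective partial map $F$ on states that is a translation on each of the at most $2n$ halves. The arcs along an orbit of $F$ form a continuously differentiable curve, called a \emph{leaf}. A leaf that crosses the same edge twice turns by at least $\pi/2$ in between.

A \emph{tube} with $P$ steps consists of a half-open interval $J$ of states, its \emph{base}, such that each of $J,F(J),\dots,F^{P-1}(J)$ lies in a single half. We call $F^k(J)$ its \emph{level} $k$, for $0\le k\le P$.

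\begin{lemma}
\label{lem:tubes}
For each $m$, at most $2nm$ sequences of halves are followed by orbits of $m$ steps. Moreover, there is a family of $\Oh(n)$ tubes with the following properties.
\begin{enumerate}[(T1)]
\item Each tube has at most $3n$ steps. Its first and last levels lie on the same gate, which carries four of its levels, and no gate carries more than four.
\item Levels of different tubes are disjoint.
\item Every orbit of $9n$ steps visits the base of a tube.
\end{enumerate}
\end{lemma}

\begin{proof}
The states that follow a given sequence of $m$ halves form a half-open interval. Its left endpoint is $F^{-k}(c)$, for some $0\le k<m$ and some left endpoint $c$ of a half. This proves the first claim.

Let $L=3n$. Among the intervals for $m=L$, call one \emph{special} if its left endpoint has the form $c$ or $F^{-(L-1)}(c)$. There are at most $4n$ special intervals. Along an orbit of $3L$ steps, let $a_k$ be the distance from the state at time $k$ to the left end of its half. At time $i$, the distance to the left end of the current interval is $\min(a_i,\dots,a_{i+L-1})$. As $i$ runs from $L$ to $2L-1$, this minimum is at some moment attained by the first or the last term. At that moment the orbit is in a special interval.

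Each special interval is the base of a tube with $3n+1$ levels. A shortest stretch of these levels that uses some gate four times is a tube satisfying (T1), which we call a candidate. Repeatedly select a remaining candidate with the widest base. After each selection, delete from the base of each remaining candidate all states whose passage through that candidate meets a level of the selected tube. This removes from a base only its intersections with intervals at least as wide as itself, so the base stays an interval or becomes empty.

The selected tubes satisfy (T1) and (T2). Every orbit of $3L$ steps passes through an original candidate between times $L$ and $3L$, and so meets a level of a selected tube during that period. Since $F$ is injective, it visited the base of that tube at most $L$ steps earlier.
\end{proof}

Fix these tubes. By (T1) and (T2), each state belongs to at most four levels, so each arc of a sector is traversed at most eight times. We refer to this as \emph{bounded overlap}.

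\section{Walls}
\label{sec:walls}

In this section, we prepare each tube so that it can absorb any loose end that reaches its base.

Consider a tube with base~$J$. For $t$ in the closure of $J$, let $x_k(t)$ be the corresponding point at level~$k$. Step $k$ leads from level $k-1$ to level~$k$. It has an angle $\theta_k$, a radius $d_k(t)$, and a length $h_k(t)=\theta_kd_k(t)$. The function $d_k$ is nonnegative and has slope $\pm1$, so $d_k(t)$ is at least the distance $\tau(t)$ from $t$ to the nearer end of~$J$.

A \emph{lap} is the part of the tube between two levels $a<b$ on the same gate. Its \emph{offset} is the number $w$ with $x_b(t)=x_a(t)+wu$; it does not depend on~$t$.

Let $w_0$ be the offset of one lap of the tube. We divide $J$ into a \emph{core}, where $\tau\ge20n|w_0|$, two \emph{margins}, where $\tau<|w_0|/(20n)$, and the remainder. Cut the remainder into $\Oh(\log n)$ intervals, called \emph{lanes}, such that a lane of width $\rho$ is at distance at least $3\rho$ from both ends of~$J$.

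When a lane $I$ is fixed, $x_k$, $d_k$, and $h_k$ denote the values at its midpoint. Thus $d_k\ge3\rho$, and $h_k/2\le h_k(t)\le2h_k$ for every $t$ within distance $\rho$ of~$I$. Define
$$H=\sum_{k=1}^Ph_k^2,\qquad
\cost(I)=\min\left\{\frac{\rho}{\sqrt H},\ \min_w\frac{\rho|w|}{H}\right\},$$
where $w$ ranges over the offsets of the laps of the tube.

\begin{lemma}
\label{lem:walls}
For a given tube, let $N=\log n+\sum_I\cost(I)$, where the sum is over its lanes. We can mark $\Oh(nN)$ points, creating $\Oh(N)$ loose ends, so that from then on any loose end in the base can be eliminated by marking $\Oh(n)$ more points, without creating a new loose end.
\end{lemma}

\begin{proof}
We mark sequences of points $x_k(t_k)$ on consecutive levels. The \emph{drift} of such a sequence in step $k$ is $|t_k-t_{k-1}|$. It serves as $\xi$ when Lemma~\ref{lem:safe} is applied to either of the two points of that step.

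A \emph{straight wall} is a sequence through all levels with constant parameter. It has no drift, and so creates at most two loose ends. A \emph{closed wall at $t$} runs through a lap from level $a$ to level $b$, with a parameter that moves monotonically from $t$ to $t-w$. It ends where it begins, because $x_b(t-w)=x_a(t)$. If its drifts satisfy Lemma~\ref{lem:safe}, it creates no loose end. We have two ways to eliminate a loose end at $t\in J$.

The first is to \emph{close} it: we mark $x_1(t),\dots,x_a(t)$ and then a closed wall at~$t$.

The second is to \emph{merge} it. Suppose that $t$ lies between two straight walls at distance $\delta$, let $g_k$ be the minimum of $h_k(\cdot)$ between these walls, and suppose that
\begin{equation}
\label{eq:merge}
5\delta^2\le\sum_kg_k^2.
\end{equation}
Starting from $t$, drift towards the left wall by $g_k^2/(5\delta)$ in step $k$, stopping on the wall as soon as it is within reach. By~\eqref{eq:merge} we reach the wall, and by Lemma~\ref{lem:safe}(b) we create no loose end.

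\emph{The core.} No preparation is needed here. On the lap with offset $w_0$, we have $\Theta=\sum\theta_k^2\ge1/(3n)$. Close a loose end using drift $|w_0|\theta_k^2/\Theta\le3n|w_0|\theta_k^2$ in step~$k$. All radii involved are at least $15n|w_0|$, so Lemma~\ref{lem:safe}(a) applies.

\emph{The margins.} Put straight walls at both ends of a margin, at distance $\delta\le|w_0|/(20n)$. Every leaf of the tube has length at least $|w_0|$, so $\sum g_k\ge|w_0|-3n\pi\delta\ge|w_0|/2$. Hence $\sum g_k^2\ge w_0^2/(12n)$, and~\eqref{eq:merge} holds.

\emph{The lanes.} Straight walls across a lane $I$ at spacing at most $\sqrt{H/20}$ satisfy~\eqref{eq:merge}, and there are $\Oh(1+\rho/\sqrt H)$ of them. Now let $w$ be the offset of any lap. If $|w|>\rho$ or $640w^2>H$, this number is also $\Oh(1+\rho|w|/H)$. If $w=0$, loose ends close without drift. So assume that $0<|w|\le\rho$ and $640w^2\le H$.

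Let the lap have $p$ steps, and let $H'$ be the sum of $h_k^2$ over these steps. For the midpoint $t$ of $I$, injectivity gives $F^{k+p}(t)=F^k(t+w)$ whenever $0\le k\le P-p$. Thus steps that are $p$ apart use the same half, and their radii differ by $|w|$. By (T1), each step of the lap corresponds in this way to at most four steps of the tube. Each of them is at most twice as long as the step of the lap, since $3|w|\le3\rho$. Therefore $H\le16H'$, and $\delta=H'/(20|w|)$ is at least $2|w|$.

Use closed walls with drift $|w|h_k^2/H'$ in step~$k$. Place them at both ends of $I$, and across $I$ at spacing at most~$\delta$. Add a straight wall at distance $|w|$ outside each end of~$I$. On every level of the lap, the marked points between the two straight walls are now at most $\delta$ apart. The drift in step $k$, multiplied by $\delta$, equals $(h_k/2)^2/5$. Hence Lemma~\ref{lem:safe}(b) applies to these closed walls, and to any closed wall added later at a parameter in~$I$. We have used $\Oh(1+\rho|w|/H)$ walls.
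\end{proof}

\section{Balanced Trees and the Number of Walls}

\begin{theorem}
\label{th:cost}
The sum of $\cost(I)$ over all lanes of all tubes is $\Oh(n\log n)$.
\end{theorem}

There are $\Oh(n\log n)$ lanes, so a constant cost per lane is affordable. We may therefore restrict attention to lanes with $H<\rho^2$. By \emph{the leaf} of a lane we mean the curve from $x_0$ to $x_P$ determined by its midpoint. Its length $\Lambda=\sum h_k$ and its angles satisfy
\begin{equation}
\label{eq:short}
\Lambda\le\rho\sqrt{3n},\qquad\sum_k\theta_k^2<1/9.
\end{equation}

\subsection{Weight-Balanced Scales}

Consider the nested square grids whose side lengths are the integer powers of two. Translate them all by the same vector, so that any two vertices at distance $D$ share a square in every grid of side at least $n^3D$. Such a vector exists. Indeed, choose it uniformly from a sufficiently large grid square. A given pair of vertices is then separated by its finest relevant grid with probability at most $2/n^3$, and there are fewer than $n^2/2$ pairs.

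A \emph{cell} is a grid square containing a vertex. Its weight $\wt(C)$ is the number of sectors with apex in~$C$. In each cell, declare one child cell of maximum weight to be \emph{heavy} and the others to be \emph{light}. Following heavy children from $C$ leads to a single vertex $o(C)$.

The parent of a light cell has at least twice its weight, so a vertex $v$ lies in at most $\log_2n$ light cells. Consequently,
\begin{equation}
\label{eq:centers}
\bigl|\{o(C):v\in C\}\bigr|\le1+\log_2n.
\end{equation}
For the same reason, the light cells with weights in $[2^j,2^{j+1})$ are disjoint, so there are at most $n/2^j$ of them. Summing over $j$ gives
\begin{equation}
\label{eq:sqrt}
\sum_{C\text{ light}}\sqrt{\wt(C)}=\Oh(n).
\end{equation}

For a power of two $\sigma$, call the pair $(v,\sigma)$ \emph{light} if $v$ lies in a light cell whose side is between $\sigma/n^6$ and $\sigma n^6$. Step $k$ of a lane is \emph{light} if this holds for its apex and for the power of two with $\sigma\le d_k<2\sigma$. A lane is \emph{light} if its light steps have total angle at least $1/100$.

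\begin{lemma}
\label{lem:light}
The light lanes have total cost $\Oh(n\log n)$.
\end{lemma}

\begin{proof}
Write $\theta_k=(h_k^2)^{1/3}(\sqrt{\theta_k}/d_k)^{2/3}$ and apply H\"older's inequality to the light steps of a light lane. This gives
$$\cost(I)\le\frac{\rho}{\sqrt H}\le1000\sum_{k\text{ light}}\sqrt{\theta_k}\,\frac{\rho}{d_k}.$$
By bounded overlap, the passages of lanes through one sector with $\sigma\le d_k<2\sigma$ have total width $\Oh(\sigma)$. It therefore suffices to bound $\sum\sqrt\theta$ over all pairs consisting of a scale $\sigma$ and a sector of radius at least $\sigma$, with angle $\theta$ and apex $v$, such that $(v,\sigma)$ is light.

Let $Q$ be a cell of side at most~$\sigma$. The sectors with apex in $Q$ and radius at least $\sigma$ have total angle $\Oh(1)$, because their truncations to radius $\sigma$ have disjoint interiors and lie in a disk of radius $3\sigma$. By the Cauchy--Schwarz inequality, they contribute $\Oh(\sqrt{\wt(Q)})$ at scale~$\sigma$.

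Now let $(v,\sigma)$ be light. If this is witnessed by a light cell $C$ of side at most $\sigma$, take $Q=C$. Otherwise, let $Q$ be the cell of side $\sigma$ containing $v$, and let $C$ be the smallest light cell containing~$Q$; then $Q$ is reached from $C$ through heavy children. In both cases $Q$ is determined by $C$ and $\sigma$, we have $\wt(Q)\le\wt(C)$, and each $C$ occurs with $\Oh(\log n)$ values of~$\sigma$. The result follows from~\eqref{eq:sqrt}.
\end{proof}

We call the remaining lanes \emph{round}, for the following reason.

\begin{lemma}
\label{lem:round}
For each round lane there are a cell $C$, with $o=o(C)$, and a number $R\ge\rho$, with the following properties.
\begin{enumerate}[(R1)]
\item Every vertex within distance $3R$ of $o$ lies in~$C$.
\item The leaf stays at distance between $0.97R$ and $R$ from $o$, and it meets every circle about $o$ at an angle less than $1/20$.
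\item Apart from steps of total angle at most $1/50$ and total length at most $0.03R$, all steps are \emph{central}: their apexes are within $\rho/n^2$ of $o$, and their radii are at least $0.9R$.
\item The polar angle about $o$ is monotone along the leaf, and it advances by at least $6\pi-3/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Declare a step central if it is not light and $d_k\le100\Lambda$. The steps with $d_k>100\Lambda$ have total angle at most $1/100$, so the noncentral steps have total angle at most $1/50$. In particular, there is a central step. Let $C$ be the cell containing its apex whose side lies in $[n^5\rho,2n^5\rho)$. This cell contains all vertices within $n^2\rho$ of that apex, and by~\eqref{eq:short} these include all central apexes.

A central step has $3\rho\le d_k\le n\rho$, so its apex lies in no light cell with side between $\rho/n^5$ and $n^6\rho$. The apex therefore follows the heavy children of $C$ down to side less than $2\rho/n^5$, and is within $\eta=\rho/n^2$ of $o=o(C)$. Let $R$ be the greatest distance from $o$ to a point of the leaf. Then $\rho\le R\le n\rho$, which gives (R1).

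For a point $x$ of the leaf with unit tangent $\nu$, put $q=\langle x-o,\nu\rangle$. On a central step we have $|q|\le\eta$, and $|x-o|$ varies by at most $2\eta$. On any arc of length $h$ and angle $\theta$, the increase of $q$ differs from $h$ by at most $R\theta$. By (T1), $q$ has the same value at the two ends of the leaf. Hence the total length $\Lambda'$ of the noncentral steps satisfies
$$\Lambda'\le R/50+6n\eta\le0.021R.$$
It follows that, everywhere on the leaf,
$$|x-o|\ge R-\Lambda'-6n\eta\ge0.97R,\qquad|q|\le\eta+\Lambda'+R/50\le0.042R.$$
These inequalities give (R2) and (R3), and they show that the polar angle is monotone.

By (R2), the difference between the tangent angle and the polar angle varies by less than $1/10$. During a lap the tangent angle changes by a multiple of $2\pi$, so the polar angle advances by a multiple of $2\pi$, up to an error of $1/10$. The multiple cannot be zero, for then the tangent would stay within $1/5$ of its initial direction and the leaf could not return to the same edge. Since the tube consists of three consecutive laps, (R4) follows.
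\end{proof}

\subsection{Binary Trees Along a Leaf}

Let $(u_k,\nu_k)$ be the frame of the gate at level $k$ of a lane. Call a stretch of consecutive steps \emph{flat} if its total angle is at most~$1$. The edges met along a flat stretch are distinct. For levels $a<b$ that bound a flat stretch, define
$$\sk(a,b)=\frac{\langle x_b-x_a,\,u_a+u_b\rangle}{1+\langle u_a,u_b\rangle}.$$
The chord of a single step is perpendicular to the bisector of its sector, so $\sk(a,a+1)=0$. Given any origin $z$, put $y_k=\langle x_k-z,u_k\rangle$ and $q_k=\langle x_k-z,\nu_k\rangle$. Thus $|q_k|$ is the distance from $z$ to the line of the gate. If $\varphi$ is the signed angle from $u_a$ to $u_b$, expanding the numerator gives
\begin{equation}
\label{eq:skew}
\sk(a,b)=y_b-y_a-(q_a+q_b)\tan(\varphi/2).
\end{equation}

A \emph{flat triple} of a lane consists of levels $a<b<c$ such that the stretch from $a$ to $c$ is flat. Its \emph{span} is $c-a$, and its \emph{defect} is
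$$\Delta=\sk(a,c)-\sk(a,b)-\sk(b,c).$$
The $y$ terms of~\eqref{eq:skew} cancel, so $\Delta$ depends only on the three gates.

\begin{lemma}
\label{lem:three}
Fix three gates. Summed over all flat triples, of all lanes, that use these gates in the given order,
$$\sum\frac{\rho|\Delta|}{(c-a)H}\le16\pi.$$
\end{lemma}

\begin{proof}
Let $\varphi$ and $\varphi'$ be the signed angles from the first gate to the second and from the second to the third. Let the origin move along the line of the middle gate, with coordinate~$s$. Then $q_b=0$, while $q_a$ and $q_c$ are affine functions of $s$ with derivatives $-\sin\varphi$ and $\sin\varphi'$. From~\eqref{eq:skew} we obtain
$$\Delta=-\frac{q_a\sin\varphi'+q_c\sin\varphi}{2\cos\frac\varphi2\cos\frac{\varphi'}2\cos\frac{\varphi+\varphi'}2}.$$
The denominator exceeds $1$ by flatness, and the numerator is $q_aq_c'-q_cq_a'$. We may assume $\Delta\ne0$. Then the point $(q_a,q_c)$ moves along a line that misses $(0,0)$ and sweeps a total angle of $\pi$ about it, so
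\begin{equation}
\label{eq:pi}
\int_{-\infty}^{\infty}\frac{|\Delta|}{q_a^2+q_c^2}\,ds\le\pi.
\end{equation}

At level $b$, a lane covers an interval of length $\rho$ on the middle gate. The leaf through any point of this interval reaches the other two lines, so on this interval
$$q_a^2+q_c^2\le\Bigl(2\sum_{a<k\le c}h_k\Bigr)^2\le4(c-a)H.$$
Each term of our sum is therefore at most four times the integral in~\eqref{eq:pi} over its interval. By flatness, the lane and the level $b$ determine $a$ and~$c$. Hence the intervals cover each point at most four times.
\end{proof}

\begin{lemma}
\label{lem:count}
For $m\ge2$, only $\Oh(nm^2)$ triples of gates are used by flat triples of span at most~$m$.
\end{lemma}

\begin{proof}
Let $S$ be a set of edges. Call a triple of gates \emph{consecutive} if it is used by a flat triple whose stretch meets $S$ in exactly these three edges. We first show that there are $\Oh(|S|)$ consecutive triples. Choose for each of them a witnessing arc of a leaf. Since lanes have positive width, we can choose the witnesses to be pairwise disjoint.

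Join two edges of $S$ if some witness passes from one to the other without meeting $S$ in between. The resulting graph is planar, so its degrees sum to at most $6|S|$. Fix a gate on an edge $f\in S$, and list the witnesses having it as their middle gate, in their order along~$f$. By the Jordan curve theorem, the sequence of their first edges contains no alternation $e,e',e,e'$. This sequence therefore changes value fewer than $2\deg(f)$ times, and the same is true for the sequence of their last edges. Hence the list has at most $4\deg(f)$ entries, which proves the claim.

Following Clarkson and Shor~\cite{CS}, put each edge into $S$ independently with probability $1/m$. A triple counted by the lemma becomes consecutive with probability at least $m^{-3}(1-1/m)^m\ge1/(4m^3)$. The expected number of consecutive triples is $\Oh(n/m)$, and the bound follows.
\end{proof}

Different lanes must use compatible binary trees, so that they share their defects. We arrange this with random priorities, as in~\cite{SA}. Give each edge of $\mathcal T$ an independent uniform priority in $[0,1]$, and let each level inherit the priority of its edge. A flat triple $a<b<c$ is \emph{active} if, among the levels from $a$ to $c$, the two smallest priorities belong to $a$ and $c$ and the third smallest belongs to~$b$.

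For a power of two $m\ge2$, call an edge \emph{$m$-low} if its priority is at most $m^{-2/3}$. An \emph{$m$-gap} is a sequence of $m$ consecutive edges along a flat stretch, none of which is $m$-low. Let $K_m$ be the set of edges that are $m$-low or belong to an $m$-gap.

\begin{lemma}
\label{lem:priorities}
There is a choice of distinct priorities such that
$$\sum_{\text{lanes}}\ \sum_{\text{active triples}}\frac{\rho|\Delta|}{H}=\Oh(n\log n)
\qquad\text{and}\qquad
\sum_m|K_m|\sqrt m\log m=\Oh(n).$$
\end{lemma}

\begin{proof}
A flat triple of span $s$ is active with probability $2/(s^3-s)\le3/s^3$. By Lemma~\ref{lem:three}, a triple of gates whose smallest span is $s$ contributes $\Oh(1/s^2)$ to the expectation of the first sum. By Lemma~\ref{lem:count}, each of the $\Oh(\log n)$ dyadic ranges of $s$ then contributes $\Oh(n)$.

By Lemma~\ref{lem:tubes}, there are at most $2nm$ potential $m$-gaps. Hence the expected size of $K_m$ is at most
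$$nm^{-2/3}+2nm^2\exp(-m^{1/3})=\Oh(nm^{-2/3}).$$
The sum of $m^{-1/6}\log m$ over the powers of two converges, so the second sum has expectation $\Oh(n)$. By Markov's inequality, both bounds hold simultaneously with positive probability.
\end{proof}

\subsection{The Cost of Round Lanes}

\begin{proofof}{Theorem~\ref{th:cost}}
Fix priorities as in Lemma~\ref{lem:priorities}. By Lemma~\ref{lem:light}, only round lanes remain. Consider one of them, with $o$ and $R$ as in Lemma~\ref{lem:round}. Let $m$ be the largest power of two such that every stretch of at most $m$ steps of the lane is flat. By~\eqref{eq:short} and (T1), we have $8\le m<3n$. Some stretch of at most $2m$ steps has total angle more than $1$, so (R3) gives
\begin{equation}
\label{eq:H}
H\ge\frac{(0.98\cdot0.9R)^2}{2m}\ge\frac{R^2}{3m}.
\end{equation}
Let $A$ be the closed annulus about $o$ with radii $R/m$ and $3R$.

\medskip\noindent\emph{Case 1: $A$ contains an endpoint $v$ of an edge of $K_m$.}
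Charge the lane to the tuple $(m,v,o,\lfloor\log_2R\rfloor)$. Given $m$, there are at most $2|K_m|$ choices for~$v$. By (R1) and~\eqref{eq:centers}, there are then $\Oh(\log n)$ choices for~$o$. Since $|v-o|/3\le R\le m|v-o|$, there are $\Oh(\log m)$ choices for the last entry.

The central steps of the lane sweep an area $\sum\theta_kd_k\rho\ge0.9R\rho$ inside the disk of radius $2R$ about~$o$. By bounded overlap, the lanes charged to one tuple therefore have total width $\Oh(R)$. By~\eqref{eq:H}, each of them costs at most $\rho/\sqrt H\le\sqrt{3m}\,\rho/R$, so each tuple is charged $\Oh(\sqrt m)$. By Lemma~\ref{lem:priorities}, the total cost in this case is
$$\Oh(\log n)\sum_m|K_m|\sqrt m\log m=\Oh(n\log n).$$

\medskip\noindent\emph{Case 2: $A$ contains no such endpoint.}
Let $f\in K_m$ be an edge crossed by the leaf. We claim that the line of $f$ passes at distance less than $R/m$ from~$o$. Otherwise $f$ contains an entire chord of the outer circle of~$A$. By (R2), this chord passes within $R/20$ of~$o$. By (R3) and (R4), some point in the interior of a central step lies on the far side of the chord from~$o$. The apex of this step lies on the near side, because $\rho/n^2<R/m$. Thus $f$ passes through the interior of a sector, which is impossible.

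It follows that $f$ contains a segment that joins the two boundary circles of $A$ and passes through the crossing point. Suppose that the polar angle of the leaf advances by a further $2\pi+1/10$ after this crossing. By (R2), the leaf crosses $f$ again during that advance, in the same direction.

Call a level a \emph{station} if its edge is $m$-low or if it belongs to an $m$-gap of this lane. The edge of every station is in~$K_m$. We now find a lap that begins and ends at stations. Consider the levels reached during the first $3\pi$ of polar advance. If one of them has an $m$-low edge, begin there and end at the next crossing found above, which exists by (R4). Otherwise all of these levels are stations, since there are more than $m$ of them, and we can begin at level~$0$. In either case the lap advances by at most $2\pi+1/10$. Its length is then at most $7R$ by (R2), and its total angle is at most $9$ by (R3). Let $w$ be its offset.

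Let $a<c$ be successive stations of this lap. Then $c-a\le m$, for otherwise there would be an $m$-gap strictly between them. Hence the stretch from $a$ to $c$ is flat. If $c=a+1$, then $\sk(a,c)=0$. If $c>a+1$, then the edges at $a$ and $c$ are both $m$-low. Indeed, an $m$-gap containing $a$ would have to end at $a$, and shifting it by one level would make $a+1$ a station; the argument for $c$ is symmetric.

In the latter case, insert a binary tree between $a$ and~$c$. Its root is the level $b$ of smallest priority strictly between them, and its subtrees are built in the same way between $a$ and $b$ and between $b$ and~$c$. Every node of this tree corresponds to an active triple, and the sum of their defects telescopes to $\sk(a,c)$.

Finally, sum~\eqref{eq:skew}, with origin $o$, over all pairs of successive stations of the lap. The differences of the $y$ terms add up to $w$, and every station has $|q|<R/m$. Since $\tan(|\varphi|/2)\le|\varphi|$ on a flat stretch, we obtain
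$$|w|\le\sum_{\text{active triples}}|\Delta|+\frac{18R}{m}.$$
By~\eqref{eq:H} and $\rho\le R$, it follows that
$$\cost(I)\le\frac{\rho|w|}{H}\le\sum_{\text{active triples}}\frac{\rho|\Delta|}{H}+54.$$
By Lemma~\ref{lem:priorities}, the sum of these bounds over the $\Oh(n\log n)$ lanes is $\Oh(n\log n)$.
\end{proofof}

\section{Conforming Triangulations}

\begin{theorem}
\label{th:main}
The edges of any $n$-vertex triangulation of a convex polygon can be cut into Gabriel subedges by $\Oh(n^2\log n)$ points.
\end{theorem}

\begin{proof}
Marking the vertices and contact points creates $\Oh(n)$ loose ends. Apply Lemma~\ref{lem:walls} to every tube. By Theorem~\ref{th:cost}, this marks $\Oh(n^2\log n)$ points and leaves $\Oh(n\log n)$ loose ends.

Take a loose end and mark the successive points of its orbit. By Lemma~\ref{lem:safe} with $\xi=0$, each step makes its two points safe in its triangle, so only the most recent state of the orbit can be loose. By (T3), within $9n$ steps the orbit either reaches the boundary of the polygon, where nothing more is needed, or reaches the base of a tube, where Lemma~\ref{lem:walls} applies. Thus $\Oh(n)$ points remove one loose end and create none. When no loose end remains, Lemma~\ref{lem:global} completes the proof.
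\end{proof}

For nonobtuse triangulations we need the following consequence of the circle packing method of~\cite{BMR}, which is proved in~\cite[Section~2]{Bis}.

\begin{lemma}[Bern--Mitchell--Ruppert, Bishop]
\label{lem:BMR}
If the edges of a triangulation are cut into a total of $N$ subedges, all of which are Gabriel, then the triangulation has a nonobtuse refinement with $\Oh(N)$ triangles.
\end{lemma}

\begin{corollary}
Every $n$-vertex PSLG has a conforming Delaunay triangulation and a conforming nonobtuse triangulation, each with $\Oh(n^2\log n)$ triangles.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} to~$\mathcal T$. The endpoints of each subedge lie on a circle with no marked point inside it, so each subedge is a side or a diagonal of a cell of the Delaunay subdivision of the marked points. The subedges do not cross, so these cells can be triangulated using all of them. This proves the first claim, and the second follows from Lemma~\ref{lem:BMR}.
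\end{proof}

\section{Conclusion}

We have shown that the worst-case sizes of conforming Delaunay triangulations and of conforming nonobtuse triangulations both lie between $\Omega(n^2)$ and $\Oh(n^2\log n)$. Whether $\Oh(n^2)$ points always suffice remains open. The logarithm enters our argument separately through the number of lanes, the hierarchy of scales, and the range of spans of the flat triples, so a quadratic bound by this method would require improving all three.

\end{document}
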